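\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Th}{\mbox{\tt Th}}
\newcommand{\Root}{\mbox{\tt Root}}
\newcommand{\Gal}{\mbox{\tt Gal}}

\begin{document}
\title{On Robinson's Question for Algebraic\\ and Transcendental Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Abraham Robinson asked whether undecidability passes from a field to its
finitely generated extensions. We show that for finite extensions this fails
completely, already inside $\overline{\Q}$: every Turing degree is the degree of
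the theory of an algebraic extension of $\Q$ whose proper finite extensions are
all decidable. For non-algebraic extensions we show that the answer is positive.
More precisely, every function field is undecidable, with the possible exception
of function fields of curves over algebraically closed fields of characteristic
$0$ and of non-real function fields of curves over real closed fields.
\end{abstract}

We write $\Th(F)$ for the first order theory of a field $F$ in the language of
rings, without parameters, and call $F$ {\em decidable} if $\Th(F)$ is recursive.

In 1973 Abraham Robinson [R] asked whether a finitely generated extension of an
undecidable field has to be undecidable. Koenigsmann [K] gave two kinds of
counterexamples. His Theorem 1 provides uncountably many undecidable fields of
transcendence degree $1$ over $\Q$ for which {\em every} proper finite extension
is decidable (an example of infinite transcendence degree goes back to [CDM]).
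His Theorem 2 provides undecidable {\em algebraic} extensions of $\Q$ for which
{\em some} finite extension is decidable. Our first result achieves both at once,
and prescribes the degree of undecidability as well.

\begin{theorem}\label{alg}
There are pairwise non-elementarily-equivalent algebraic extensions $F_\lambda$
of $\Q$, indexed by the sequences $\lambda\in\{0,1\}^{\N}$, such that
$\Th(F_\lambda)$ is Turing equivalent to $\lambda$ and every proper finite
extension of $F_\lambda$ is decidable.
\end{theorem}

In Theorem 1 of [K] the proper finite extensions are, in addition, elementarily
equivalent to each other. This cannot be asked for here, because an algebraic
extension of $\Q$ is never elementarily equivalent to a proper subfield.

In all these examples the decidable extension is finite. We prove that there are
no counterexamples of any other kind, which settles the remaining half of
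Robinson's question:

\begin{theorem}\label{trans}
Every finitely generated non-algebraic extension of an undecidable field is
undecidable.
\end{theorem}

So, for non-recursive $\lambda$, a finitely generated extension of $F_\lambda$ is
decidable precisely when it is algebraic and proper.

Theorem \ref{trans} was predicted in [K] on the basis of the following
conjecture, which for rational function fields goes back to Malcev.

\begin{conjecture}\label{conj}{\em ([K], Conjecture 3)}
All finitely generated non-algebraic extensions $E$ of any field $F$ are
undecidable.
\end{conjecture}

Undecidability results for such $E$ have been obtained under various hypotheses:
\begin{itemize}
\item in positive characteristic ([ES1], [ES2]);
\item for formally real $E$, and for $F$ contained in a $p$-adic field
([Den], [KR2], [MB2], [E2], [BDD]);
\item for $E$ of transcendence degree at least $2$ over an algebraically closed
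field ([KR1], [E1]), and for $F$ carrying a suitable valuation ([Dem]);
\item for large $F$ with $F(\sqrt{-1})$ not algebraically closed, and for certain
$F$ with a large subfield (Daans [Da], building on Becher, Daans and Dittmann
[BDD]). Here {\em large} means that a smooth curve with a rational point has
infinitely many.
\end{itemize}
The last item is the closest predecessor of the next theorem, in which no
largeness or other arithmetic hypothesis remains.

\begin{theorem}\label{main}
Let $E/F$ be a finitely generated non-algebraic field extension. Exclude the case
where $E$ has characteristic $0$ and transcendence degree $1$ over $F$, and
\begin{itemize}
\item $F$ is algebraically closed, or
\item $F$ is real closed and $E$ is not formally real.
\end{itemize}
Then $E$ is undecidable. In characteristic $0$, moreover, $E$ interprets the ring
$\Z$ with parameters, and every theory of fields having $E$ as a model is
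undecidable.
\end{theorem}

In particular, $F(t)$ is undecidable for every field $F$ that is not
algebraically closed. Theorem \ref{trans} follows at once from Theorem
\ref{main}, since algebraically closed and real closed fields are decidable by
Tarski's theorems. The new content of Theorem \ref{main} lies in characteristic
$0$; in positive characteristic we quote [ES2].

The characteristic $0$ results listed above concern the existential theory with
parameters, about which we prove nothing. The usual route to them is an
existential definition of a valuation ring, and in [BDD] and [Da] this rests on
local-global principles which are not available over an arbitrary base field.
Our point is that for the full theory one does not have to define the valuation
ring. It is enough to exhaust it by a uniformly definable family of subsets, and
this can be done by an elementary argument with norms (Lemma \ref{approx}).
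Detecting poles by norm equations is a classical device (cf.\ [Ru], [Sh]), as is
recovering arithmetic from uniformly definable finite sets (cf.\ [JR]). The copy
of $\Z$ that we use is that of Denef [Den] and Moret-Bailly [MB2].

We do not prove Conjecture \ref{conj} in the two excluded cases, where all places
of $E/F$ have algebraically closed residue fields and Lemma \ref{approx} does not
apply. The second case would follow from the first, because $E$ interprets
$E(\sqrt{-1})$ without parameters. Thus the conjecture is now equivalent to a
positive answer to the following:

\begin{question}
Is every function field in one variable over an algebraically closed field of
characteristic $0$ undecidable?
\end{question}

This includes the old problem about $\mathbb{C}(t)$; see [Sc], [DF] and [CFTY]
for recent work on that field.

Section 1 collects the results that we quote. Theorem \ref{alg} is proved in
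section 2 and Theorem \ref{main} in section 3. These two sections are independent
of each other.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tools from field arithmetic}

The absolute Galois group of a field $M$ is denoted by $G_M$. The field $M$ is
{\bf PAC} if every absolutely irreducible variety over $M$ has an $M$-rational
point. This property has a recursive axiomatization ([FJ], Proposition 11.3.2).
In characteristic $0$ we call $M\cap\overline{\Q}$ the {\bf algebraic part} of
$M$, and we let $\Root(M)$ be the set of monic polynomials in $\Z[X]$ with a root
in $M$. This set determines the algebraic part up to isomorphism ([FJ], Lemma
20.6.3).

Let $\Q^{cm}$ be the field obtained by adjoining $\sqrt{-1}$ to the field of all
totally real numbers. It contains all roots of unity. The absolute Galois group
of the totally real numbers is topologically generated by the complex
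conjugations in $G_\Q$, so $G_{\Q^{cm}}$ is topologically generated by the
products $cc'$ of two complex conjugations.

\begin{fact}\label{cm}{\em ([MB1], [GPR]; see [K], section 1)}\\
The field $\Q^{cm}$ and all its algebraic extensions are PAC.
\end{fact}

\begin{fact}\label{pac}{\em ([FJ], Theorem 11.6.2, Proposition 22.7.6 and Theorem 20.3.3)}\\
{\em (a)} If $M$ is PAC then $G_M$ is projective. A projective pro-$p$ group is a
free pro-$p$ group.\\
{\em (b)} Let $M_1,M_2$ be PAC fields of characteristic $0$ with the same
algebraic part $E$. If some isomorphism $G_{M_1}\to G_{M_2}$ commutes with the
restriction maps onto $G_E$, then $M_1\equiv M_2$.
\end{fact}

\begin{fact}\label{ikeda}{\em (Ikeda; [FJ], Proposition 16.4.5)}\\
Let $L/\Q$ be a finite Galois extension with group $\Gamma$, and let $I$ be a
finite $\Gamma$-module. Then there are a Galois extension $L'/\Q$ containing $L$
and an isomorphism $\Gal(L'/\Q)\cong I\rtimes\Gamma$ under which restriction to
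$L$ becomes the projection onto $\Gamma$.
\end{fact}

\begin{fact}\label{norm}{\em ([Se], Chapter XIV, \S2, Proposition 4)}\\
Let $p$ be a prime, let $L$ be a field containing a primitive $p$-th root of
unity, and let $b,f\in L^\times$. Then $b$ is a norm from $L(\sqrt[p]{f})$ if and
only if $f$ is a norm from $L(\sqrt[p]{b})$.
\end{fact}

For the next fact put $h(X):=X^3+X+1$. The elliptic curve $y^2=h(x)$ has
$j$-invariant $6912/31$, so it has no complex multiplication. We identify a place
of a function field with its normalized discrete valuation.

\begin{fact}\label{MB}{\em ([MB2], Theorem 1.8(ii), and [Den], Lemmas 3.1 and 3.2)}\\
Let $L/k$ be a function field in one variable of characteristic $0$, and let $w$
be a place of $L/k$ with residue field $k$.\\
{\em (a)} There is $T\in L$ with $w(T)=-1$ such that the elliptic curve
$$A:\quad h(T)\,y^2=h(x)$$
satisfies $A(L)=A(k(T))$.\\
{\em (b)} The point $(T,1)$ has infinite order, and $A(k(T))$ is generated by
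this point and the $2$-torsion.\\
{\em (c)} For $n\neq 0$ write $n\cdot(T,1)=(x_n,y_n)$. Then $x_n/(Ty_n)\in\Q(T)$
takes the value $n$ at $T=\infty$.
\end{fact}
In the notation of [MB2], part (a) is the case $\Gamma=E$, $\pi=1/x$, $Q=\{w\}$,
with $T$ the inverse of a good function.

The following proposition takes the place of Proposition 9 in [K]. It is a
routine consequence of the model theory of PAC fields, and we include the proof
for completeness.

\begin{proposition}\label{dec}
Let $E$ be an algebraic extension of $\Q^{cm}$ such that $G_E$ is a pro-$p$
group. Then $\Th(E)$ is Turing equivalent to $\Root(E)$.
\end{proposition}
{\em Proof:}
Clearly $\Root(E)$ is recursive in $\Th(E)$. For the converse let
$e\in\N\cup\{\infty\}$ be the dimension of $E^\times/(E^\times)^p$ over
$\mathbb{F}_p$. Let $\Sigma$ be the set of axioms which say of a field $M$ that it
is PAC of characteristic $0$, that the degree of each irreducible polynomial over
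$M$ is a power of $p$, that $M^\times/(M^\times)^p$ has dimension $e$ (infinite
dimension if $e=\infty$), and that $\Root(M)=\Root(E)$. This set is recursive in
$\Root(E)$, and $E\models\Sigma$ by Fact \ref{cm}. It remains to see that
$\Sigma$ is complete.

Let $M$ be a countable model of $\Sigma$. We may assume that its algebraic part
is $E$. Let $d$ be the dimension of $M^\times/E^\times(M^\times)^p$. If $e$ is
finite then $d=0$, as $E^\times/(E^\times)^p$ embeds into $M^\times/(M^\times)^p$.
If $e=\infty$ then, by compactness, we can replace $M$ by a countable elementary
extension with $d=\aleph_0$. So we may assume that $d$ does not depend on $M$.

By Fact \ref{pac}(a), $G_M$ and $G_E$ are free pro-$p$ groups. By Kummer theory,
the surjection of Frattini quotients induced by the restriction
$\rho:G_M\to G_E$ has a kernel $V$ of rank $d$. Since $\rho$ maps the Frattini
subgroup onto the Frattini subgroup, $\ker\rho$ maps onto $V$. Lift a fixed basis
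of $G_E$ to $G_M$, and lift a basis of $V$ to $\ker\rho$ (all families are taken
to converge to $1$). Together these elements induce a basis of the Frattini
quotient, so they form a basis of $G_M$. Hence the pair $(G_M,\rho)$ is, up to
isomorphism, independent of $M$. By Fact \ref{pac}(b), $\Sigma$ is complete.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{alg}}

Fix an odd prime $p$. As in [K] we work above $\Q^{cm}$ (for other constructions
of decidable algebraic PAC fields see [JS]). We shall build $G_{F_\lambda}$ as an
inverse limit of finite $p$-groups. Each digit of $\lambda$ will be stored in a
cohomology class which is non-zero on the group constructed so far, but zero on
all its proper subgroups. A proper open subgroup will therefore remember only
finitely many digits.

Let $\Gamma$ be the Galois group of a finite Galois extension of $\Q$. By a
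complex conjugation in $\Gamma$ we mean the image of one in $G_\Q$; these form a
conjugacy class. We let $\Gamma^+$ be the image of $G_{\Q^{cm}}$ in $\Gamma$. It
is the normal subgroup generated by the products of two complex conjugations.

Let $q$ be the order of a Sylow $p$-subgroup of $\Gamma$, let $R:=\Z/q\Z$, and let
$I(\Gamma)$ be the augmentation ideal of the group ring $R[\Gamma]$, with $\Gamma$
acting by left multiplication. In $I(\Gamma)\rtimes\Gamma$ we have
\begin{equation}\label{conjug}
(m,1)\,(0,\sigma)\,(m,1)^{-1}=((1-\sigma)m,\sigma).
\end{equation}
For a subgroup $P\leq\Gamma$ put $P^{(0)}:=\{(0,\sigma)\mid\sigma\in P\}$. If $P$
is a non-trivial $p$-group, put also
$$P^{(1)}:=\{(r(\sigma-1),\sigma)\mid\sigma\in P\},\qquad\mbox{where }r:=|P|/p.$$
As $\sigma\mapsto r(\sigma-1)$ is a cocycle, $P^{(1)}$ is a subgroup. Both
$P^{(0)}$ and $P^{(1)}$ project isomorphically onto $P$.

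\begin{lemma}\label{lifts}
Let $L\subseteq L'$ be as in Fact \ref{ikeda}, with $\Gamma=\Gal(L/\Q)$ and
$\Gamma'=\Gal(L'/\Q)=I(\Gamma)\rtimes\Gamma$. Let $P$ be a non-trivial
$p$-subgroup of $\Gamma^+$. Then:\\
{\em (a)} $P^{(0)}$ and $P^{(1)}$ are contained in $(\Gamma')^+$.\\
{\em (b)} $P^{(1)}$ is not conjugate in $\Gamma'$ to a subgroup of
$\Gamma^{(0)}$.\\
{\em (c)} For every proper subgroup $H$ of $P$, the preimage of $H$ in $P^{(1)}$
is conjugate in $\Gamma'$ to $H^{(0)}$.
\end{lemma}
{\em Proof:}
(a) A complex conjugation $c\in\Gamma$ lifts to a complex conjugation
$(m,c)\in\Gamma'$. This has order at most $2$, so $cm=-m$. As $p$ is odd, we can
write $m=(1-c)(m/2)$. By (\ref{conjug}), $(0,c)$ is then a complex conjugation
too. It follows that $P^{(0)}\subseteq(\Gamma')^+$.

Next, $J:=\{x\in I(\Gamma)\mid (x,1)\in(\Gamma')^+\}$ is a $\Gamma$-submodule. For
$x\in I(\Gamma)$, the element $((1-c)x,1)=((1-c)x,c)\,(0,c)$ is a product of two
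complex conjugations, so $(1-c)x\in J$. Taking $x=(1-c)/2$ gives $1-c\in J$. The
identity $\sigma\tau-1=\sigma(\tau-1)+(\sigma-1)$ now shows that $\sigma-1\in J$
for all $\sigma\in\Gamma^+$. Hence $P^{(1)}\subseteq(\Gamma')^+$.

(b) Otherwise, by (\ref{conjug}), there is $m\in I(\Gamma)$ with
$(1-\sigma)m=r(\sigma-1)$ for all $\sigma\in P$. Then $m+r\in R[\Gamma]$ is
$P$-invariant, so its augmentation lies in $|P|R$. But this augmentation is
$|P|/p$, which is not in $|P|R$ because $|P|$ divides $q$.

(c) Here $|H|$ divides $r$. The element
$$m:=\frac{r}{|H|}\Big(\sum_{\tau\in H}\tau\Big)-r$$
lies in $I(\Gamma)$ and satisfies $(1-\sigma)m=r(\sigma-1)$ for all
$\sigma\in H$. Apply (\ref{conjug}).
\qed
\medskip

Inside a recursive copy of $\overline{\Q}$ we now construct a tower
$L_0\subseteq L_1\subseteq\ldots$ of finite Galois extensions of $\Q$, with groups
$\Gamma_s$. Let $f_0,f_1,\ldots$ be a recursive list of the monic polynomials in
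$\Z[X]$.
\begin{itemize}
\item $L_0$ is the splitting field of $X^p-2$.
\item $L_{2j+1}$ is an extension of $L_{2j}$ as in Fact \ref{ikeda}, together with
an identification $\Gamma_{2j+1}=I(\Gamma_{2j})\rtimes\Gamma_{2j}$. We take the
first one found in a search through all finite Galois extensions of $\Q$.
\item $L_{2j+2}$ is the splitting field of $f_j$ over $L_{2j+1}$.
\end{itemize}
The union of the tower is $\overline{\Q}$. The fields $L_s$, the groups $\Gamma_s$
and $\Gamma_s^+$, and the restriction maps are computable from $s$.

For a field $M\subseteq\overline{\Q}$ let $H_s$ be the image of $G_M$ in
$\Gamma_s$, and let $[H_s]$ be its conjugacy class in $\Gamma_s$. Then
\begin{equation}\label{classes}
\Root(M)\mbox{ is Turing equivalent to the sequence }([H_s])_{s\in\N}.
\end{equation}
Indeed, $f_j\in\Root(M)$ if and only if $H_{2j+2}$ fixes a root of $f_j$.
Conversely, for $U\leq\Gamma_s$ let $f_U$ be the minimal polynomial of an integral
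primitive element of the fixed field of $U$. Then $f_U\in\Root(M)$ if and only if
$H_s$ is conjugate to a subgroup of $U$. So $[H_s]$ is the class of any $U$ of
least order with $f_U\in\Root(M)$.

Given $\lambda\in\{0,1\}^\N$, define $p$-subgroups $P_s\leq\Gamma_s^+$ as follows.
\begin{itemize}
\item $P_0:=\Gamma_0^+$. This group has order $p$: the complex conjugations act on
the roots of $X^p-2$, suitably indexed by $\mathbb{F}_p$, as the maps
$i\mapsto\beta-i$, and their products are the translations.
\item $P_{2j+1}:=P_{2j}^{(\lambda(j))}$. This lies in $\Gamma_{2j+1}^+$ by Lemma
\ref{lifts}(a).
\item $P_{2j+2}$ is the first Sylow $p$-subgroup, in a fixed enumeration, of the
preimage of $P_{2j+1}$ in $\Gamma_{2j+2}^+$.
\end{itemize}
Each $P_{s+1}$ maps onto $P_s$. So $G:=\varprojlim P_s$ is a closed pro-$p$
subgroup of $G_{\Q^{cm}}$ with image $P_s$ in $\Gamma_s$. Let $F_\lambda$ be its
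fixed field. Proposition \ref{dec} applies to $F_\lambda$ and to all its finite
extensions.

The sequence $(P_s)$ is recursive in $\lambda$. Conversely, by Lemma
\ref{lifts}(b), $\lambda(j)=0$ if and only if $P_{2j+1}$ is conjugate to a
subgroup of $\Gamma_{2j}^{(0)}$. So $\lambda$ is determined by, and recursive in,
the sequence $([P_s])$. By (\ref{classes}) and Proposition \ref{dec}, the theories
$\Th(F_\lambda)$ are pairwise distinct, and $\Th(F_\lambda)$ is Turing equivalent
to $\lambda$.

Finally, let $E\subseteq\overline{\Q}$ be a proper finite extension of
$F_\lambda$, and let $H_s$ be the image of $G_E$ in $\Gamma_s$. As $G_E$ is open
in $G$, it contains the kernel of $G\to P_{s_0}$ for some $s_0$. For $s\geq s_0$,
therefore, $H_s$ is a {\em proper} subgroup of $P_s$, and $H_{s+1}$ is its preimage
in $P_{s+1}$.

If $s\geq s_0$ is even, then $[H_{s+1}]=[H_s^{(0)}]$, whatever the corresponding
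digit of $\lambda$ may be. This is Lemma \ref{lifts}(c).

If $s\geq s_0$ is odd, let $N$ be the kernel of $\Gamma_{s+1}^+\to\Gamma_s^+$.
Then $P_{s+1}\cap N$ is a Sylow $p$-subgroup of $N$, and
$|H_{s+1}|=|H_s|\cdot|P_{s+1}\cap N|$. So $H_{s+1}$ is a Sylow $p$-subgroup of the
preimage of $H_s$ in $\Gamma_{s+1}^+$.

In both cases $[H_{s+1}]$ can be computed from $s$ and $[H_s]$ without reference
to $\lambda$. Hence the sequence $([H_s])$ is recursive. By (\ref{classes}) and
Proposition \ref{dec}, $E$ is decidable.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}

In this section $p$ is an arbitrary prime. The key step is the following

\begin{lemma}\label{approx}
Let $L$ be a field containing a primitive $p$-th root of unity. Let $w$ be a
discrete valuation on $L$ with valuation ring $\mathcal{O}$ and uniformizer $\pi$.
Assume that the residue field has characteristic $0$ and contains an element which
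is not a $p$-th power. For $b\in L$ put
$$D_b:=\{x\in L\mid 1+\pi x^p\mbox{ is a norm from the $L$-algebra }L[Y]/(Y^p-b)\}.$$
Then for every finite set $X\subseteq\mathcal{O}$ there is $b\in L$ with
$X\subseteq D_b\subseteq\mathcal{O}$.
\end{lemma}
{\em Proof:}
Choose $a\in\mathcal{O}$ whose residue is not a $p$-th power. For $x\in X$ put
$f_x:=1+\pi x^p$, and let
$$M:=L(\sqrt[p]{f_x}\mid x\in X).$$
This is a finite Galois extension of $L$. By Hensel's Lemma each $f_x$ is a $p$-th
power in the completion $L_w$. So $w$ splits completely in $M$, that is,
$M\otimes_LL_w\cong L_w\times\cdots\times L_w$. By weak approximation there is
$z\in M$ whose image is congruent to $(a,1,\ldots,1)$ modulo $\pi$. Put
$$b:=N_{M/L}(z),$$
so that $b\equiv a\pmod{\pi}$.

The polynomial $Y^p-b$ is irreducible modulo $\pi$. Thus $L[Y]/(Y^p-b)$ is the
field $L(\sqrt[p]{b})$, and $w$ is inert in it. Hence every non-zero norm from
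this field has its value in $p\Z$. If $w(x)<0$ then
$w(1+\pi x^p)=1+p\,w(x)\notin p\Z$. This proves $D_b\subseteq\mathcal{O}$.

Now let $x\in X$. By transitivity of the norm, $b$ is a norm from the subfield
$L(\sqrt[p]{f_x})$ of $M$. By Fact \ref{norm}, $f_x$ is a norm from
$L(\sqrt[p]{b})$. Hence $x\in D_b$.
\qed
\medskip

The degree of $M$ grows with $X$, but $M$ serves only to find $b$. The relation
$x\in D_b$ is defined by a single formula in $x,b,\pi$. We do not know how to
define the set of those $b$ for which $D_b\subseteq\mathcal{O}$, and the next
proof is arranged so that the other values of $b$ do no harm.

\begin{proposition}\label{arith}
Let $L/k$ be a function field in one variable of characteristic $0$ which has a
place with residue field $k$. Assume that $k$ contains a primitive $p$-th root of
unity and that $k^\times\neq(k^\times)^p$. Then $L$ interprets the ring $\Z$ with
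parameters.
\end{proposition}
{\em Proof:}
Let $w$ be such a place and $\mathcal{O}$ its valuation ring. Take $T$ and $A$ as
in Fact \ref{MB}, and form the sets $D_b$ with $\pi:=1/T$. In what follows,
`definable' means definable in $L$ with the parameter $T$.

By Fact \ref{MB}(a) and (b), the infinite cyclic group generated by $(T,1)$ equals
$$2A(L)\ \cup\ \big((T,1)+2A(L)\big).$$
So this group is definable, together with its group law and its generator. We
identify it with $(\Z,+,1)$. The map $\Z\to L$, $n\mapsto\xi_n$, given by
$\xi_0:=0$ and $\xi_n:=x_n/(Ty_n)$ for $n\neq0$, is definable as well. The
restriction of $w$ to $\Q(T)$ is the valuation at $T=\infty$. By Fact \ref{MB}(c)
we therefore have, for all $i,j\in\Z$,
\begin{equation}\label{square}
j=i^2\quad\Longleftrightarrow\quad T(\xi_j-\xi_i^2)\in\mathcal{O}.
\end{equation}

For $b\in L$ and $s\in\Z$ put
$$S_b:=\{(i,j)\in\Z^2\mid T(\xi_j-\xi_i^2)\in D_b\}.$$
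Let $S_{b,s}$ be the set of those $(i,j)\in S_b$ for which there are
$(i_1,j_1),\ldots,(i_4,j_4)\in S_b$ with $j+j_1+j_2+j_3+j_4=s$. These sets are
definable uniformly in $b$ and $s$.

We claim that integers $m,s$ satisfy $s=m^2$ if and only if there is $b\in L$ such
that
\begin{itemize}
\item[(i)] $S_{b,s}$ is the graph of a partial function,
\item[(ii)] $(0,0)\in S_{b,s}$ and $(m,s)\in S_{b,s}$,
\item[(iii)] if $(i,j)\in S_{b,s}$ and $i\neq\pm m$, then both $(i+1,j+2i+1)$ and
$(i-1,j-2i+1)$ lie in $S_{b,s}$.
\end{itemize}

Suppose that (i)--(iii) hold for some $b$, about which nothing else is assumed.
Starting from $(0,0)$, induction on $|i|$ shows that $(i,i^2)\in S_{b,s}$ whenever
$|i|\leq|m|$. So both $(m,m^2)$ and $(m,s)$ lie in $S_{b,s}$, and (i) gives
$s=m^2$.

Conversely, let $s=m^2$. By (\ref{square}), the finite set
$$X:=\{T(\xi_{i^2}-\xi_i^2)\mid i\in\Z,\ |i|\leq|m|\}$$
is contained in $\mathcal{O}$. Lemma \ref{approx} provides $b$ with
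$X\subseteq D_b\subseteq\mathcal{O}$. Using (\ref{square}) again, we get
$$\{(i,i^2)\mid |i|\leq|m|\}\ \subseteq\ S_b\ \subseteq\ \{(i,i^2)\mid i\in\Z\}.$$
By the second inclusion, every element of $S_{b,s}$ has the form $(i,i^2)$ with
$i^2\leq m^2$. On the other hand, if $|i|\leq|m|$ then $m^2-i^2$ is a sum of four
squares of integers of absolute value at most $|m|$, by Lagrange's theorem. So
$(i,i^2)\in S_{b,s}$ by the first inclusion. Altogether
$$S_{b,s}=\{(i,i^2)\mid |i|\leq|m|\},$$
and this set satisfies (i)--(iii). The claim is proved.

Conditions (i)--(iii) are first order, so squaring is definable on our copy of
$\Z$. Since $2mn=(m+n)^2-m^2-n^2$, so is multiplication.
\qed
\medskip

We turn to Theorem \ref{main}. In positive characteristic every finitely generated
non-algebraic extension of a field is undecidable by [ES2], section 7, which
completes [ES1]. So let the characteristic be $0$. Choose a transcendence basis
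$t_1,\ldots,t_d$ of $E/F$ and put $K:=F(t_1,\ldots,t_{d-1})$. Then $E/K$ is a
function field in one variable.

First we find a place of $E/K$ whose residue field $k_0$ is not algebraically
closed. If $K(\sqrt{-1})$ is not algebraically closed then, by the Artin--Schreier
theorem, no finite extension of $K$ is, and any place will do. Otherwise $d=1$,
and $K=F$ is algebraically closed or real closed. By the hypothesis of the
theorem, $F$ is then real closed and $E$ is formally real. In this case $E/F$ has
a place with residue field $F$, by the Artin--Lang theorem.

Let $N/k_0$ be a non-trivial finite Galois extension. Let $k_1$ be the fixed field
of a subgroup of $\Gal(N/k_0)$ of prime order $p$, and let $k$ be obtained from
$k_1$ by adjoining a primitive $p$-th root of unity. As $[k:k_1]$ is prime to $p$,
the extension $Nk/k$ is cyclic of degree $p$. Kummer theory gives
$k^\times\neq(k^\times)^p$.

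Let $C$ be the smooth projective curve over $K$ with function field $E$. Our place
and the inclusion $k_0\subseteq k$ define a $k$-rational point of $C\times_Kk$.
Let $L$ be the function field of the component through this point. Then $L$ is a
finite extension of $E$, and $L/k$ satisfies the hypotheses of Proposition
\ref{arith}. Using the structure constants of a basis of $L/E$ as parameters, $E$
interprets $L$. Therefore $E$ interprets $\Z$, and hence $(\N,+,\cdot)$, with
parameters.

It remains to remove the parameters, which is done in the usual way. Let $\mathsf{Q}$
be R.~M.~Robinson's finitely axiomatized, essentially undecidable arithmetic
[TMR]. For an arithmetical sentence $\varphi$, let $\varphi^*$ be the
parameter-free sentence in the language of rings which says: for all values of the
parameters for which the formulas of our interpretation define a model of
$\mathsf{Q}$, this model satisfies $\varphi$. Let $\Sigma$ be a theory of fields
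with $E\models\Sigma$. Then $\{\varphi\mid\Sigma\vdash\varphi^*\}$ is the theory of
a class of models of $\mathsf{Q}$ which contains $\N$. It is thus a consistent
extension of $\mathsf{Q}$, and so undecidable. As $\varphi\mapsto\varphi^*$ is
recursive, $\Sigma$ is undecidable. This applies in particular to $\Sigma=\Th(E)$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{CFTY}
\bibitem[BDD]{BDD} K. J. Becher, N. Daans, P. Dittmann, {\em Uniform existential
definitions of valuations in function fields in one variable}, arXiv:2311.06044.

\bibitem[CDM]{CDM} G. Cherlin, L. van den Dries, A. Macintyre, {\em The elementary
theory of regularly closed fields}, unpublished manuscript (cited after [K]).

\bibitem[CFTY]{CFTY} G. Conant, J. Freitag, C. Terry, J. Ye, {\em Progress on the
stable fields conjecture}, arXiv:2611.31356.

\bibitem[Da]{Da} N. Daans, {\em Existentially defining valuations in function
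fields over large fields}, arXiv:2512.04896.

\bibitem[DF]{DF} S. Dembner, C. Franklin, {\em $\mathbb{C}(t)$ has the strict order
property}, arXiv:2611.30227.

\bibitem[Dem]{Dem} J. Demeyer, {\em Hilbert's Tenth Problem for function fields
over valued fields in characteristic zero}, arXiv:0902.0247.

\bibitem[Den]{Den} J. Denef, {\em The Diophantine problem for polynomial rings and
fields of rational functions}, Trans. Amer. Math. Soc. 242 (1978), 391--399.

\bibitem[E1]{E1} K. Eisentr\"ager, {\em Hilbert's tenth problem for function fields
of varieties over $\mathbb{C}$}, Int. Math. Res. Not. (2004), 3191--3205.

\bibitem[E2]{E2} K. Eisentr\"ager, {\em Hilbert's tenth problem for function fields
of varieties over number fields and $p$-adic fields}, J. Algebra 310 (2007),
775--792.

\bibitem[ES1]{ES1} K. Eisentr\"ager, A. Shlapentokh, {\em Undecidability in function
fields of positive characteristic}, Int. Math. Res. Not. (2009), 4051--4086.

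\bibitem[ES2]{ES2} K. Eisentr\"ager, A. Shlapentokh, {\em Hilbert's Tenth Problem
over function fields of positive characteristic not containing the algebraic
closure of a finite field}, J. Eur. Math. Soc. 19 (2017), 2103--2138;
arXiv:1306.2669.

\bibitem[FJ]{FJ} M. Fried, M. Jarden, {\em Field Arithmetic}, 3rd edition, Springer,
2008.

\bibitem[GPR]{GPR} B. Green, F. Pop, P. Roquette, {\em On Rumely's local-global
principle}, Jahresber. Deutsch. Math.-Verein. 97 (1995), 43--74.

\bibitem[JS]{JS} M. Jarden, A. Shlapentokh, {\em On decidable algebraic fields},
arXiv:1502.03885.

\bibitem[KR1]{KR1} K. H. Kim, F. W. Roush, {\em Diophantine undecidability of
$\mathbb{C}(t_1,t_2)$}, J. Algebra 150 (1992), 35--44.

\bibitem[KR2]{KR2} K. H. Kim, F. W. Roush, {\em Diophantine unsolvability over
$p$-adic function fields}, J. Algebra 176 (1995), 83--110.

\bibitem[K]{K} J. Koenigsmann, {\em On a question of Abraham Robinson's}, Israel J.
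Math. 214 (2016); arXiv:1309.7138.

\bibitem[MB1]{MB1} L. Moret-Bailly, {\em Groupes de Picard et probl\`emes de Skolem
II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem[MB2]{MB2} L. Moret-Bailly, {\em Elliptic curves and Hilbert's tenth problem
for algebraic function fields over real and $p$-adic fields}, J. Reine Angew. Math.
587 (2005), 77--143; arXiv:math/0409103.

\bibitem[R]{R} A. Robinson, {\em Metamathematical problems}, J. Symbolic Logic 38
(1973), 500--516.

\bibitem[JR]{JR} J. Robinson, {\em On the decision problem for algebraic rings}, in:
Studies in Mathematical Analysis and Related Topics, Stanford Univ. Press, 1962,
297--304.

\bibitem[Ru]{Ru} R. Rumely, {\em Undecidability and definability for the theory of
global fields}, Trans. Amer. Math. Soc. 262 (1980), 195--217.

\bibitem[Sc]{Sc} T. Scanlon, {\em Decidability of some complicated structures
definable in $\mathbb{C}(t)$}, arXiv:2508.17485.

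\bibitem[Se]{Se} J.-P. Serre, {\em Local Fields}, Springer, 1979.

\bibitem[Sh]{Sh} A. Shlapentokh, {\em First order decidability and definability of
integers in infinite algebraic extensions of rational numbers}, arXiv:1307.0743.

\bibitem[TMR]{TMR} A. Tarski, A. Mostowski, R. M. Robinson, {\em Undecidable
Theories}, North-Holland, 1953.
\end{thebibliography}
\end{document}
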